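\documentclass[12pt]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}[section]
  \newtheorem{lemma}[theorem]{Lemma}
  \newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
  \newtheorem{problem}[theorem]{Problem}
  \newtheorem{observation}[theorem]{Observation}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Nonrational and nonpolytopal $f$-vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{$f$-vector, rational polytope, Gorenstein$^*$ lattice, Lawrence polytope, universality}

\begin{abstract}
We show that the $f$-vector of a polytope can encode the representability of any matroid of rank $3$. It follows that some polytopes share their $f$-vector with no rational polytope, that in all large dimensions some Gorenstein$^*$ meet semi-lattices share their $f$-vector with no polytope, and that recognizing $f$-vectors of polytopes is $\exists\R$-hard. The examples are Lawrence spheres over weighted matroids.
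\end{abstract}

\maketitle

\section{Introduction}
Let $\K$ be a subfield of $\R$. Call a vector $(f_0,\dots,f_{d-1})$ \emph{polytopal over $\K$} if it is the $f$-vector of a $d$-polytope with vertices in $\K^d$, and \emph{polytopal} if this holds for $\K=\R$. Rational polytopes, real polytopes and Gorenstein$^*$ meet semi-lattices give three different classes of face posets. The problem we address is whether face numbers alone can tell these classes apart.

\begin{problem}(See \cite{Ziegler,BZflag,BZ}, where the emphasis is on $d=4$.)\label{prob}

(a) Is every polytopal vector polytopal over $\Q$?

(b) Is the $f$-vector of every Gorenstein$^*$ meet semi-lattice of rank $d$ polytopal?
\end{problem}

Both answers are positive for $d\le 3$, by Steinitz's theorem. They are also positive for simplicial polytopes and spheres, by perturbation and the $g$-theorem \cite{BL,Adiprasito,PP}, and for polytopes and spheres with at most $d+3$ vertices \cite{Grunbaum,Kleinschmidt}. Many nonrational polytopes are known \cite{Grunbaum,Mnev,RG}, as are many nonpolytopal spheres, see e.g.\ \cite{BN,FL}, but those results concern a given face poset and leave open whether another one has the same face numbers. Brinkmann and Ziegler \cite{BZ} answered (b) in the negative for $d=4$, by a computer enumeration. We know of no published answer to (a) for any $d\geq4$, or to (b) for any $d\geq 5$. For the complexity of the set of $f$-vectors in a fixed dimension, see \cite{SZ,Nevo}.

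We answer both questions in the negative in all large dimensions, by means of a universality theorem for $f$-vectors. By a \emph{lattice sphere} we mean a regular CW decomposition of a sphere whose face poset, with the empty face included, is a meet semi-lattice. Such a poset is Gorenstein$^*$.

\begin{theorem}\label{thm:main}
Let $M$ be a simple matroid of rank $3$. For every sufficiently large $d$ there is a vector $f\in\Z^d$ such that

(a) for every subfield $\K\subseteq\R$, $f$ is polytopal over $\K$ iff $M$ is representable over $\K$, and

(b) if $M$ is orientable then $f$ is the $f$-vector of a lattice $(d-1)$-sphere.

\noindent
Moreover, one such pair $(d,f)$, with $f_0=d+4$, can be computed from $M$ in polynomial time.
\end{theorem}

\begin{corollary}\label{cor:main}
(a) Let $\K\subseteq\R$ be a finite extension of $\Q$. For every sufficiently large $d$ there is a $d$-polytope whose $f$-vector is not polytopal over $\K$.

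(b) For every sufficiently large $d$ there is a lattice $(d-1)$-sphere whose $f$-vector is not polytopal.

(c) Deciding whether a vector $(f_0,\dots,f_{d-1})$ with $f_0=d+4$ is polytopal is $\exists\R$-complete.
\end{corollary}

Here $\exists\R$ is the class of problems that reduce in polynomial time to the solvability of systems of polynomial equations and inequalities over $\R$. We also give two explicit examples.

\begin{theorem}\label{thm:52}
There is a $52$-polytope with $56$ vertices whose $f$-vector is polytopal only over fields containing $\cos(2\pi/7)$. There is a lattice $51$-sphere with $56$ vertices whose $f$-vector is not polytopal.
\end{theorem}

The approach has a parallel in the work of Billera and Nevo \cite{BN}. They show that a local move on a Bier poset changes its toric $h$-polynomial by a term that depends only on the element moved. For their spheres, this writes the toric $g$-polynomial as a sum of local terms, one for each element of an auxiliary poset, in degrees dictated by its rank. We use a similar expansion for Lawrence spheres, and read it backwards. The terms are indexed by the flats of a matroid, and weights on the points move them to different degrees, so that the matroid can be recovered from their sum. Bayer and Sturmfels \cite{BS} showed that the matroid determines the $f$-vector of its Lawrence polytope. The main new step is a converse, Lemma \ref{lem:rigid}, which applies to \emph{all} polytopes with the given $f$-vector.

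Section \ref{sec:prelim} collects facts on oriented matroids, Gale transforms, Lawrence spheres and slopes. In Section \ref{sec:compute} we compute the $f$-vector of a Lawrence sphere, recover the matroid from it, and prove the results above. Section \ref{sec:last} treats sharpness, shellability and what is left open.

\section{Preliminaries}\label{sec:prelim}
\textbf{Oriented matroids.}
Our reference is \cite{OM}. Let $\A$ be an oriented matroid of rank $r$ on $[n]$, with rank function $\rk$, and let $\mu$ be the M\"obius function of its lattice of flats. A covector $X$ partitions $[n]$ into $X^+$, $X^-$ and the flat $X^0$. If $\A$ is given by vectors $a_1,\dots,a_n\in\R^r$, its covectors are the sign patterns of linear functionals on these vectors.

Call $S\subseteq[n]$ \emph{positive} if it is a union of positive circuits; the empty set is positive. For vectors this means that $\sum_{i\in S}\lambda_ia_i=0$ for some $\lambda_i>0$. By Farkas' lemma, $S$ is positive iff every covector $X$ with $X^-\cap S=\emptyset$ vanishes on $S$.

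\begin{theorem}(\cite[Chapter 4]{OM})\label{thm:OM}
(a) The covectors form a poset in which all intervals are Eulerian and $X$ has rank $r-\rk X^0$.

(b) For a flat $J$, the number of covectors with $X^0=J$ is $\sum_{J'}|\mu(J,J')|$, summed over the flats $J'\supseteq J$.

(c) Suppose that $[n]$ is positive, and let $d=n-r-1$. Then the nonempty positive sets, ordered by reverse inclusion, form the face poset of a lattice $(d-1)$-sphere. The face $S$ has dimension $d-|S|+\rk S$.
\end{theorem}

The poset in (c) is the Las Vergnas face lattice of the dual of $\A$, with its maximum removed.

Throughout, $t=1+x$. Define
$$\Psi(\A)=\sum_{S\text{ positive}}x^{|S|+r-\rk S},\qquad
H(\A)=\sum_{X}(-1)^{r-\rk X^0}\,t^{\,n-|X^-|},$$
where $X$ runs over all covectors. In the situation of Theorem \ref{thm:OM}(c), $\Psi(\A)$ carries the same information as the $f$-vector of the sphere:
\begin{equation}\label{eq:f}
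\Psi(\A)=x^r\Big(1+\sum_{i=0}^{d-1}f_i\,x^{d-i}+x^{d+1}\Big).
\end{equation}
The next identity is a standard type of Euler characteristic computation. For vectors in general position, compare \cite{Welzl}.

\begin{observation}\label{obs:Euler}
$H(\A)=\sum_{S\text{ positive}}(-1)^{r-\rk S}x^{|S|}$.
\end{observation}
\begin{proof}
Expand $t^{n-|X^-|}$ as the sum of $x^{|S|}$ over the sets $S$ disjoint from $X^-$. We have to show, for a fixed $S$, that
$$\sum_{X:\ X^-\cap S=\emptyset}(-1)^{\rk X^0}$$
equals $(-1)^{\rk S}$ if $S$ is positive, and $0$ otherwise.

Deleting an element $e\notin S$ does not change this sum. Indeed, a covector $Z$ of $\A\setminus e$ has either one extension to $\A$, whose zero set has rank $\rk Z^0$, or three extensions, whose zero sets have ranks $\rk Z^0$, $\rk Z^0$ and $\rk Z^0+1$. So we may assume $S=[n]$. The nonnegative covectors are closed under composition, hence they form an interval $[0,Y]$, and $Y=0$ iff $S$ is positive. Now use Theorem \ref{thm:OM}(a).
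\end{proof}

For a flat $L$, let $T_L$ be the sum of $x^{|S|}$ over the positive sets $S$ with closure $L$, and let $H_L=H(\A|L)$. Applying Observation \ref{obs:Euler} to the restriction $\A|L$ gives the first of the identities
\begin{equation}\label{eq:rec}
\sum_{J\subseteq L}(-1)^{\rk L-\rk J}\,T_J=H_L,\qquad
\Psi=\sum_L x^{r-\rk L}\,T_L,
\end{equation}
and the second is immediate. Both sums are over flats. Thus the polynomials $H_L$ determine the $T_L$ recursively, and then $\Psi$.

\textbf{Gale transforms.}
Let $P$ be a $d$-polytope with $n$ vertices in $\K^d$, and let $r=n-d-1$. It has a Gale transform $a_1,\dots,a_n$, which spans $\K^r$ and has sum zero \cite[Section 5.4]{Grunbaum}. The positive sets are the complements of the vertex sets of faces, so \eqref{eq:f} holds with the $f$-vector of $P$. If some $a_i=0$ then $P$ is a pyramid. Conversely, any $n$ vectors that span $\K^r$ and have sum zero are a Gale transform of $n$ points in $\K^d$. The boundary of the convex hull of these points realizes the sphere of Theorem \ref{thm:OM}(c).

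\textbf{Lawrence spheres.}
A \emph{weighted matroid} $(M,w)$ is a simple matroid $M$ of rank $r\geq3$ on a set $E$ of \emph{points}, with a positive integer $w(p)$ for each $p\in E$. The weight $w(L)$ of a set is the sum of the weights of its points. We write
$$s=w(E),\qquad m=\max\{w(L):\ L\text{ a hyperplane of }M\},$$
and put $n=2s$ and $d=n-r-1$.

Given an orientation of $M$, replace each point $p$ by $w(p)$ copies of $p$ and $w(p)$ copies of $-p$. The ground set of the resulting oriented matroid is positive, and we call the $(d-1)$-sphere given by Theorem \ref{thm:OM}(c) a \emph{Lawrence sphere} over $(M,w)$. This is Lawrence's construction, see \cite{BM,BS}. If the orientation comes from a representation over $\K$, the sphere is the boundary of a polytope with vertices in $\K^d$.

We will enlarge matroids by adding a coloop, a point placed freely on a line, or a point placed freely in the whole matroid (a \emph{free point}). None of these operations affects representability over an infinite field. None affects orientability, by lexicographic extension \cite[Section 7.2]{OM}. Adding a free point makes a simple matroid connected, and does not change the maximum cardinality of a hyperplane. Finally, Crapo \cite{Crapo} showed that
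$$\beta(M)=(-1)^{r-1}\sum_L\mu(\emptyset,L)(r-\rk L)$$
is positive when $M$ is connected.

\textbf{Slopes.}
The explicit examples rest on two results about planar point sets.

\begin{theorem}\label{thm:slopes}
Let $V$ be a set of $k\geq7$ points in $\R^2$, no three of them collinear.

(a) If the lines spanned by $V$ have at most $k$ slopes, then $V$ is an affine image of the vertex set of a regular $k$-gon. (\cite{Jamison})

(b) If they have exactly $k+1$ slopes, then $V$ is an affine image of $k$ vertices of a regular $(k+1)$-gon. (\cite{Pilatte})
\end{theorem}

In case (a), four consecutive vertices satisfy $v_3-v_0=(1+2\cos\frac{2\pi}{k})(v_2-v_1)$. Hence $V\subseteq\K^2$ forces $\cos\frac{2\pi}k\in\K$.

Let $G_k$ be the rank $3$ matroid formed by the vertices of a regular $k$-gon and the $k$ points at infinity on its chords. In a representation over $\K$, a projective transformation over $\K$ sends the latter $k$ points to infinity. So $G_k$ is representable over $\K\subseteq\R$ only if $\cos\frac{2\pi}k\in\K$.

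\section{Computing and decoding the $f$-vector}\label{sec:compute}
We first expand the $f$-vector of a Lawrence sphere into terms indexed by flats. For flats $J\subseteq L$ of $M$, let $\tau(J,L)=\sum_{J\subseteq J'\subseteq L}|\mu(J,J')|$. This number is positive.

\begin{lemma}\label{lem:expansion}
For a Lawrence sphere over $(M,w)$ and a flat $L$ of $M$,
\begin{equation}\label{eq:H}
H_L=t^{w(L)}\sum_{J\subseteq L}(-1)^{\rk L-\rk J}\,\tau(J,L)\,t^{w(J)}.
\end{equation}
\end{lemma}
\begin{proof}
The restriction to $L$ has $2w(L)$ elements. By Theorem \ref{thm:OM}(b), it has $\tau(J,L)$ covectors that vanish exactly on the copies of the points of $J$. Each of them has $w(L)-w(J)$ negative entries.
\end{proof}

Equations \eqref{eq:rec} and \eqref{eq:H} do not involve the orientation. We use them to define $T_L$, $\Psi(M,w)$ and $H(M,w):=H_E$ for every weighted matroid, and we let $f(M,w)\in\Z^d$ be the vector read from $\Psi(M,w)$ by \eqref{eq:f}. Should $\Psi(M,w)$ not have the shape \eqref{eq:f}, then $M$ is not orientable, and we take the nonpolytopal vector $f(M,w)=(n,0,\dots,0)$. By \eqref{eq:rec},
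\begin{equation}\label{eq:diff}
\Psi(M,w)-H(M,w)=\sum_{L\neq E}\big((t-1)^{r-\rk L}-(-1)^{r-\rk L}\big)\,T_L.
\end{equation}

In rank $3$ this is explicit. Let $p$ range over the points and $\ell$ over the lines, including the two-point lines. Let $\deg p$ be the number of lines through $p$, and put
$$b=\sum_\ell(|\ell|-1),\qquad C=\sum_\ell t^{w(\ell)}-\sum_p(\deg p)\,t^{w(p)}.$$
Then
\begin{align}
H(M,w)&=t^s\,(t^s-2C-2b-2),\label{eq:H3}\\
\Psi(M,w)&=H(M,w)+t\sum_\ell T_\ell+(t^2-2t)\sum_pT_p+t^3-3t^2+3t,\label{eq:Psi3}
\end{align}
where $T_p=(t^{w(p)}-1)^2$ and
\begin{equation}\label{eq:Tl}
T_\ell=t^{w(\ell)}\Big(t^{w(\ell)}-2\sum_{p\in\ell}(t^{w(p)}-1)\Big)+\sum_{p\in\ell}T_p-1 .
\end{equation}

Our counterpart of the local move in \cite{BN} is to \emph{relax} a three-point line, that is, to replace it by three two-point lines.

\begin{lemma}\label{lem:move}
Let $M$ have rank $3$, let $M_\ell$ be obtained by relaxing a three-point line $\ell$, and let $\Pi=\prod_{p\in\ell}(t^{w(p)}-1)$. Then
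\begin{equation*}
\begin{split}
H(M_\ell,w)-H(M,w)&=2t^s\,\Pi,\\
\Psi(M_\ell,w)-\Psi(M,w)&=\Pi\,\big(2t^s-2t^{w(\ell)+1}+t\,\Pi\big).
\end{split}
\end{equation*}
So the change in the $f$-vector depends only on $s$ and on the three weights. If $M$ is orientable then so is $M_\ell$.
\end{lemma}
\begin{proof}
The move adds $1$ to $b$ and $-\Pi-1$ to $C$, which gives the first formula.

For any line, let $e_i$ be the elementary symmetric polynomials in the quantities $t^{w(p)}-1$ of its points. Then \eqref{eq:Tl} reads $T_\ell=(t^{w(\ell)}-e_1)^2-2e_2-1$. This equals $e_2^2$ for a two-point line. For the three-point line $\ell$ it equals $e_2^2+e_3(2+2e_2+e_3)$, while the three lines replacing $\ell$ contribute $e_2^2-2e_1e_3$ in total. As $e_3=\Pi$ and $1+e_1+e_2+e_3=t^{w(\ell)}$, the sum over lines in \eqref{eq:Psi3} drops by $\Pi(2t^{w(\ell)}-\Pi)$. This gives the second formula.

Finally, represent an orientation of $M$ by pseudolines, and push one of them off the triple crossing that corresponds to $\ell$.
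\end{proof}

We turn to the converse direction. Call $(M,w)$ \emph{spread} if $M$ is connected and $s\geq 3m+2$.

\begin{lemma}\label{lem:rigid}
Let $(M,w)$ be spread, and let $P$ be any $d$-polytope with vertices in $\K^d$ and $f$-vector $f(M,w)$. Then $\partial P$ is a Lawrence sphere over a weighted matroid $(M',w')$ of rank $r$ and total weight $s$, whose hyperplanes have weight at most $m$. Moreover, $M'$ is representable over $\K$, and
$$\Psi(M',w')=\Psi(M,w),\qquad H(M',w')=H(M,w).$$
\end{lemma}
\begin{proof}
Write $\Psi=\Psi(M,w)$ and $H=H(M,w)$. By \eqref{eq:H}, $H-t^n$ involves only the powers $t^s,\dots,t^{s+m}$, and the coefficient of $t^s$ is nonzero. By induction on $L$, $\deg T_L\le 2w(L)$. A flat $L$ of corank $j\geq1$ has $w(L)+j-1\leq m$, so \eqref{eq:diff} gives
\begin{equation}\label{eq:low}
\deg(\Psi-H)\leq 2m+1.
\end{equation}

First we show that $P$ is highly neighborly. We have $\deg(\Psi-t^n)\le s+m$. Comparing coefficients of $x^{n-k}$ in \eqref{eq:f} yields
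$$f_{k-1}(P)=\binom nk\qquad\text{for }1\le k<s-m .$$
In particular $P$ has $n$ vertices. Every $(k-1)$-face is affinely spanned by a set of $k$ vertices, and by more than one such set unless it is a simplex. Hence every set of fewer than $s-m$ vertices is the vertex set of a face.

Let $\A=(a_1,\dots,a_n)$ be a Gale transform of $P$ in $\K^r$, so that $\Psi(\A)=\Psi$. Let $X$ be a nonzero covector. If $|X^-|<s-m$ then $[n]\setminus X^-$ is positive, so $X$ vanishes on it. Then $-X$ is nonnegative and nonzero, which is impossible since $[n]$ is positive. The same applies to $-X$, and so
\begin{equation}\label{eq:sides}
|X^-|\geq s-m,\qquad |X^+|\geq s-m,\qquad |X^0|\leq 2m .
\end{equation}

Next we show that $H(\A)=H$. By \eqref{eq:sides}, a set $S$ of corank $j\geq1$ in $\A$ has $|S|+j-1\leq2m$. By Observation \ref{obs:Euler}, only such sets contribute to $\Psi(\A)-H(\A)$, so this difference has degree at most $2m+1$. Also by \eqref{eq:sides}, all exponents of $t$ in $H(\A)$ are at least $s-m\geq 2m+2$. In view of \eqref{eq:low}, both $H(\A)$ and $H$ consist of the terms of $\Psi$, written in powers of $t$, of degree at least $2m+2$. Thus they are equal.

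Let $X$ be a covector with $|X^-|$ as large as possible. Then $\rk X^0=0$, since otherwise a perturbation of the functional would enlarge $X^-$. So the terms of lowest degree in $H(\A)$ all have the sign $(-1)^r$, and they do not cancel. The lowest degree in $H$ is $s$, and therefore
\begin{equation}\label{eq:half}
|X^-|\leq n-s=s\qquad\text{for every covector }X.
\end{equation}

Now we show that no $a_i$ is zero. Otherwise $P$ is a pyramid. Then $\Psi$ has one factor $1+x$ from the apex and another from Euler's relation for the base, so $t^2$ divides $\Psi$. On the other hand, setting $t=0$ in \eqref{eq:rec} and \eqref{eq:H} shows that, for the flats of $M$, the constant term of $T_L$ is $(-1)^{\rk L}\mu(\emptyset,L)$. By \eqref{eq:diff}, the coefficient of $t$ in $\Psi$ is then
$$\sum_L(r-\rk L)(-1)^{r-\rk L-1}(-1)^{\rk L}\mu(\emptyset,L)=\beta(M)>0,$$
a contradiction.

By \eqref{eq:half}, a functional that vanishes on none of the $2s$ vectors is therefore negative on exactly $s$ of them. Given $i$, choose a functional that vanishes on exactly those $a_j$ that lie in $\R a_i$. Perturb it once to be positive on $a_i$, and once to be negative on $a_i$. Comparing the two, we see that the two rays of $\R a_i$ carry equally many of the vectors.

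Let $M'$ be the matroid of the distinct subspaces $\R a_i$, and let $w'$ count the vectors on each ray. Then $M'$ is representable over $\K$, and $\partial P$ is a Lawrence sphere over $(M',w')$. Its polynomials are $\Psi(\A)=\Psi$ and $H(\A)=H$, and the bound on hyperplanes is the last inequality in \eqref{eq:sides}.
\end{proof}

It remains to choose the weights so that $H(M,w)$ determines $M$.

\begin{lemma}\label{lem:points}
In the setting of Lemma \ref{lem:rigid}, suppose that the weights $w(p)$ are distinct and lie in an interval $[W,2W)$. Then there is a weight preserving bijection between the points of $M$ and those of $M'$.
\end{lemma}
\begin{proof}
For any weighted matroid, the nonempty flats of least weight are points, and they enter \eqref{eq:H} with the same sign. So the least weight of a point is the least positive exponent in $t^{-s}H$. Hence all the weights of $M'$ are at least $W$, and in both matroids the flats of rank at least $2$ have weight at least $2W$. For both, then, the exponents of $t^{-s}H$ in $[W,2W)$ are exactly the weights of points that lie in this range. Thus each of the distinct numbers $w(p)$ is the weight of a point of $M'$. These numbers add up to $s$, so $M'$ has no other points.
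\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We enlarge $M$ to a matroid $\widetilde M$ by the operations of Section \ref{sec:prelim}, and choose $w$ so that $(\widetilde M,w)$ is spread and any matroid $M'$ given by Lemma \ref{lem:rigid} is isomorphic to $\widetilde M$. Then $f=f(\widetilde M,w)$ is as required. Indeed, Lemma \ref{lem:rigid} gives the ``only if'' part of (a), and Lawrence spheres over $(\widetilde M,w)$ give the ``if'' part and (b). Below, $\widetilde M$ has the points $1,\dots,N$, and $h$ is the maximum cardinality of its hyperplanes.

Let $d$ be large. If $d$ is odd, add a coloop to $M$. In either case the rank $r\in\{3,4\}$ is now such that $s=(d+r+1)/2$ is an integer. Add free points, at least one, until $N\geq4h$. Put
$$w(i)=W+2^i\quad(i<N),\qquad w(N)=W+2^N+j,$$
where $W$ and $0\le j<N$ are the integers for which the total weight is $s$. As $d$ is large, so is $W$. Hence the weights lie in $[W,2W)$, distinct sets of points have distinct weights, and $s\geq4hW\geq3m+2$. Identify the points of $\widetilde M$ and $M'$ by Lemma \ref{lem:points}. By \eqref{eq:H}, in either matroid a set $L$ is a flat iff $t^{s+w(L)}$ occurs in $H$. So $M'=\widetilde M$.

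These weights are exponentially large, and for the last assertion we proceed differently. On every line of $M$ with at least three points, place one new point freely. Then add free points, at least one, until $N\geq5h$. Put
$$W=7N^3,\qquad w(i)=W+i+2Ni^2 .$$
These weights are distinct and lie in $[W,\frac32W)$, so $s\geq 5hW\geq3m+2$. For $i\neq j$, the sum $w(i)+w(j)$ determines $i+j$ and $i^2+j^2$, and hence $\{i,j\}$.

Identify the points of $\widetilde M$ and $M'$ as before. By \eqref{eq:H3}, the two matroids have the same polynomial $C$. Points have weight less than $2W$, pairs have distinct weights in $[2W,3W)$, and larger sets have weight at least $3W$. So each point has the same degree in both matroids, and they have the same two-point lines.

Let $\ell$ be any other line of $\widetilde M$, and let $p$ be the point that was placed on it. All lines of $\widetilde M$ through $p$ except $\ell$ are two-point lines. They are lines of $M'$ too, and $M'$ has exactly one further line through $p$. That line consists of $p$ and all the remaining points, so it is $\ell$. Thus every line of $\widetilde M$ is a line of $M'$. As two points lie on a unique line, $M'=\widetilde M$.

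Here $N$ is polynomial in the size of $M$, and $d=2s-4=O(N^4)$. Hence $f$ can be computed in polynomial time from \eqref{eq:Psi3}, and $f_0=2s=d+4$.
\end{proof}

For the small examples the weights are not distinct, and we use the low degree terms of $\Psi$ as well.

\begin{proof}[Proof of Theorem \ref{thm:52}]
Let $M_1=G_7$, with weight $3$ on the vertices of the heptagon and weight $1$ on the points at infinity. Its lines are the line at infinity and the $21$ chords, all of weight $7$, and $7$ two-point lines of weight $4$. The vertices have degree $7$, and the points at infinity have degree $5$. Let $M_2$ be obtained by relaxing one chord. By Lemma \ref{lem:move}, $M_2$ is orientable, and the polynomials $C$ of the two matroids are
\begin{equation*}
\begin{split}
C_1&=22t^7+7t^4-49t^3-35t,\\
C_2&=21t^7+t^6+9t^4-51t^3-36t.
\end{split}
\end{equation*}
Both matroids are connected, with $s=28$ and $m=7$, so both are spread, with $n=56$ and $d=52$. Thus $f(M_1,w)$ is polytopal, and $f(M_2,w)$ is the $f$-vector of a lattice sphere.

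Suppose that $f(M_i,w)$ is polytopal over $\K$, and let $(M',w')$ be given by Lemma \ref{lem:rigid}. By \eqref{eq:H3}, it has the same $b$ and $C$ as $M_i$. Call a point \emph{light} if its weight is $1$. For a weighted matroid of rank $3$ with $N$ points, of which $k$ are light, and in which the degrees of the light points add up to $D$, equations \eqref{eq:Psi3} and \eqref{eq:Tl} give
$$\Psi\equiv(b-2N+3)\,t+(N+4k-2D-3)\,t^2\pmod{t^3}.$$
Also, $-D$ is the coefficient of $t$ in $C$. Therefore $M'$ has $N=14$, $k=7$ and $D\leq36$.

The points other than a given light point $p$ have total weight $27$, and a line through $p$ carries at most $6$ of this weight. So $\deg p\geq5$, and if $\deg p=5$ then every line through $p$ has weight at least $4$. As $D\le36$, all light points but at most one have degree $5$. Hence no line has weight $2$. Since $C_i$ has no term $t^2$, no point has weight $2$ either. The seven points that are not light have total weight $21$, so each has weight $3$. Call their set $V$.

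Since $C_i$ has no term $t^5$, no line has weight $5$. All lines have weight at most $7$, so no line contains exactly two light points. By the Sylvester--Gallai theorem, the seven light points are collinear. Their line contains no point of $V$, and we send it to infinity by a projective transformation over $\K$. Then $V\subseteq\K^2$, and no three points of $V$ are collinear. The coefficient of $t^6$ in $C_i$ counts the pairs in $V$ whose direction is not a light point.

For $i=1$ there is no such pair. So $V$ has at most $7$ slopes, and $\cos\frac{2\pi}7\in\K$ by Theorem \ref{thm:slopes}(a).

For $i=2$ there is exactly one such pair. The other $20$ pairs use all seven light points, since at most three pairs are parallel. So $V$ has exactly $8$ slopes, one of which occurs only once. But among seven vertices of a regular octagon every slope occurs at least twice. This contradicts Theorem \ref{thm:slopes}(b).
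\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (a), apply Theorem \ref{thm:main} to $G_k$, where $k\geq7$ is a prime with $(k-1)/2>[\K:\Q]$. As $\cos\frac{2\pi}k$ has degree $(k-1)/2$, it does not lie in $\K$.

For (b), apply Theorem \ref{thm:main} to $M_2$. This matroid is orientable, and it is not representable over $\R$ because $f(M_2,w)$ is not polytopal.

For (c), real representability of rank $3$ matroids is $\exists\R$-hard; see \cite{KMM}, which builds on \cite{Mnev}. After passing to the simplification, Theorem \ref{thm:main} reduces it to our problem. For membership in $\exists\R$, guess $d+4$ vectors with sum zero that span $\R^3$, together with the signs of their $3\times3$ minors. There are polynomially many flats and covectors, and they can be listed from these signs. Hence \eqref{eq:rec} lets us check \eqref{eq:f} in polynomial time.
\end{proof}

\section{Concluding remarks}\label{sec:last}
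The number $d+4$ of vertices in Theorem \ref{thm:52} cannot be lowered, by the results on $d+3$ vertices quoted in the introduction. Since the flag $f$-vector determines the $f$-vector, Theorem \ref{thm:52} and Corollary \ref{cor:main}(a,b) also hold for flag $f$-vectors, and equivalently for the $cd$-index.

The spheres in Corollary \ref{cor:main}(b) can be taken to be shellable. Indeed, the dual of a Lawrence sphere is the boundary of a tope of an oriented matroid, and this is a shellable lattice sphere \cite[Section 4.3]{OM}. Its $f$-vector is the reverse of the original one, so by polarity it is not polytopal either.

Over $\Q$ we get a consequence for decidability. By Theorem \ref{thm:main}, an algorithm that recognizes the $f$-vectors of rational polytopes would decide which rank $3$ matroids are representable over $\Q$. By \cite{Sturmfels}, it would then decide whether a polynomial with integer coefficients has a rational zero.

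Our arguments do not settle Problem \ref{prob} in every dimension. They say nothing for $d\le51$, and we have not tried to optimize the thresholds in Corollary \ref{cor:main}. Also, the dimension in Theorem \ref{thm:main} grows with the matroid. We do not know whether there is a single $d$ for which no number field suffices to realize all $f$-vectors of $d$-polytopes.

\end{document}
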